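\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\Real}{\mathop{\rm Re}}
\newcommand{\Image}{\mathop{\rm Im}}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\eps}{\varepsilon}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}

\begin{document}
\noindent 2020 Mathematics Subject Classification 11M41, 11M26, 11F66

\begin{center}
{\bf\large More than one tenth of the zeros of a linear combination of degree two cuspidal L-functions lie on the critical line}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove that at least $10.5\%$ of the non-trivial zeros of a real linear combination of Hecke L-functions with complex class group characters lie on the critical line and have odd order. The proportion does not depend on the number of terms. The result holds for arbitrary holomorphic newforms of a common weight and level, and for Epstein zeta-functions of large fundamental discriminant.
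\end{abstract}

\section{Introduction}

Selberg \cite{Se42} showed that the critical line carries a positive proportion of the zeros of $\zeta(s)$, and Hafner \cite{Ha} obtained the first theorem of this kind in degree two. Explicit proportions in degree two come from the method of Levinson \cite{Le} and Conrey \cite{Co}; see \cite{Be}, \cite{CFKLT}. The best of them is due to Andersen and Thorner \cite{AT}, who obtained $6.96\%$ for the L-function of one newform, and $8.96\%$ under the generalized Ramanujan conjecture.

The Riemann hypothesis is false for a general linear combination of L-functions. If the combination has a functional equation, one still expects almost all of its zeros to be on the critical line. Bombieri and Hejhal \cite{BH} deduced this from GRH and a hypothesis on the spacing of zeros. Unconditionally, Selberg \cite{Se99} obtained a positive proportion for combinations of Dirichlet L-functions. Dousselin \cite{Do} made this explicit, and Lamzouri \cite{La} recently reached $31\%$ for two terms. In degree two, Rezvyakova \cite{R1} proved that the proportion is $\gg 1/m$ for a combination of $m$ Hecke L-functions with complex class group characters. In \cite{R2} she obtained a positive proportion for the Epstein zeta-function.

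Here we replace $\gg1/m$ by the absolute constant $0.105$. This improves on both bounds of \cite{AT} even for $m=1$. The conjectured proportion $1$ remains out of reach, and we do not prove that the zeros we find are simple.

From \cite{BH}, \cite{Se99} and \cite{R1} we take the principle that near most points one term of the combination dominates. The factor $1/m$ in \cite{R1} appears because a mean value over $[T,2T]$ is spent on each of the $m$ sets of dominance. We show that our mean values are distributed among these sets in proportion to their measures.

To detect zeros we use the index of a Hermitian form. For polynomials this is the method of Hermite, Schur and Cohn (see \cite{KN}). The index of Weil's form was studied by Bombieri \cite{Bo}, and the argument published by Alp\"oge and Furman \cite{AF} combines it with a Hilbert--Schmidt norm to place two thirds of the zeros of $\zeta(s)$ on the line. In degree two that argument gives nothing, since the available test functions are too short. We replace $L'/L$ in Weil's form by the ratio of a Levinson--Conrey auxiliary function to $L$. Longer test functions can then be handled by shifted convolution sums, and the problem becomes one of counting large singular values of a Hankel form. We split this form, in the manner of Vaughan's identity, into a linear and a bilinear part. We also need the twisted second moment with twists of length $T^{1/4-\eps}$. This length is conditional in \cite{AT}, and is known for $|\zeta|^4$ from \cite{Wa}, \cite{BBLR}; we prove it unconditionally in the form required.

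The results are stated in \S2. In \S3 they are derived from three lemmas. The non-diagonal terms are estimated in \S4, and the three lemmas are proved in \S\S5--7.

\section{Definitions and statement of the main result}

Let $f_1,\dots,f_m$ be distinct normalized holomorphic cuspidal newforms of weight $k\ge1$ and level $q$, with arbitrary characters. We normalize their L-functions to have critical line $\Real s=1/2$ and write
$$
L_j(s)=\sum_{n\ge1}r_j(n)n^{-s},\qquad L_j(s)^{-1}=\sum_{n\ge1}\mu_j(n)n^{-s}.
$$
By the theorems of Deligne and Deligne--Serre the local roots have modulus at most $1$, so $|r_j(n)|,|\mu_j(n)|\le\tau(n)$. For any function $g$ put $g^*(s)=\overline{g(1-\bar s)}$. With a suitable $\omega_j$ of modulus $1$, the functional equation is
$$
\omega_jL_j=X\cdot(\omega_jL_j)^*,\qquad
X(s)=\Bigl(\frac{\sqrt q}{2\pi}\Bigr)^{1-2s}\frac{\Gamma(\frac{k+1}2-s)}{\Gamma(s+\frac{k-1}2)} .
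$$
For real $c_j$, not all zero, set
$$
F(s)=\sum_{j=1}^m c_j\omega_jL_j(s).
$$
Then $F=XF^*$, and $F$ has $\frac T\pi\log T+O(T)$ zeros with $T\le\Image s\le2T$. Let $N_0(T)$ be the number of distinct zeros of odd order on the segment $s=1/2+it$, $T\le t\le2T$.

\begin{theorem}
There is $T_0$, depending on $f_1,\dots,f_m$ but not on the $c_j$, such that for $T\ge T_0$
\begin{equation}\label{main}
N_0(T)\ge0.105\,\frac T\pi\log T .
\end{equation}
\end{theorem}

If $\psi$ is a complex (that is, non-real) class group character of $\mathbb Q(\sqrt{-D})$, then $L_\psi$ is the L-function of a newform with $k=1$, $q=D$ and $\omega=1$. So Theorem 1 applies to all the combinations considered in \cite{R1}.

\begin{theorem}
There is an absolute constant $D_0$ with the following property. If $F$ is the Epstein zeta-function of an integral positive definite binary quadratic form of fundamental discriminant $-D$, and $D\ge D_0$, then \eqref{main} holds for $T\ge T_0(D)$.
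\end{theorem}

In Theorem 2 the combination has $m'$ further terms $c_jL_j$, $m<j\le m+m'$, which come from real characters. Each such $L_j$ is a product of two Dirichlet L-functions and has the same functional equation. In Theorem 1 we put $m'=0$. Let $n_j=1$ for $j\le m$ and $n_j=2$ for $j>m$. Rankin--Selberg theory (see \cite[Ch.~5]{IK}) gives
\begin{equation}\label{RS}
\sum_{p\le x}\frac{r_i(p)\overline{r_j(p)}}p=\delta_{ij}n_j\log\log x+O(1),\qquad
\sum_{p\le x}\frac{|r_j(p)|^2\log p}p\sim n_j\log x .
\end{equation}

The letters $c,C$ denote positive constants that may change from line to line. All constants may depend on the L-functions and on the fixed weights chosen below, but not on the $c_j$.

\section{The Hermitian form approach}

Put
$$
\nu=2.2001,\quad \ell=\nu+0.4,\quad \cL=\frac{\log T}\nu,\quad K=\log\log T,\quad R=K^{1/4},\quad Y=T^{1/K^3},
$$
$$
P_j(t)=\sum_{p\le Y}\frac{r_j(p)}{p^{1/2+it}},\qquad \cN_j=e^{\Real P_j(t)},\qquad
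\cP(t)=\Bigl(\frac{\Real P_j(t)}{\sqrt{K/2}}\Bigr)_{j\le m+m'} .
$$
Let $\gamma$ be the law of a vector of independent centred Gaussian variables with variances $n_j$.

Near a given $t\in[T,2T]$ we regard functions of $s$ as functions of $z=u+iv$, where
$$
s=\tfrac12+it-iz/\cL .
$$
The critical line becomes the real axis, and $g^*(z)=\overline{g(\bar z)}$. The term $n^{-s}$ is a multiple of $e^{i\xi z}$ with $\xi=\log n/\cL$; we call $\xi$ its \emph{frequency}. By Stirling's formula,
\begin{equation}\label{stir}
\frac d{dz}\log X=2i\nu+O(1/\cL)\qquad(|u|\le3\cL^2,\ |v|\le21R).
\end{equation}

Throughout, \emph{smooth} means that the derivatives of order $n$ are locally bounded by $C^{n+1}n!^{3/2}$. This Gevrey class is closed under products and contains cut-off functions. If $\phi$ is smooth and supported in $[\alpha,\beta]$, repeated integration by parts gives
\begin{equation}\label{gev}
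\check\phi(z):=\frac1{2\pi}\int\phi(\xi)e^{i\xi z}d\xi\ll\max(e^{-\alpha v},e^{-\beta v})\,e^{-c|z|^{2/3}} .
\end{equation}

Fix $j\le m$ and omit it from the notation. For a smooth compactly supported $\phi(\xi,\eta)$ define
$$
\cD[\phi](s)=\sum_{n,a\ge1}\frac{r(n)\mu(a)}{(na)^s}\,\phi\Bigl(\frac{\log n}\cL,\frac{\log a}\cL\Bigr),
$$
$$
\cE(\phi)=|\phi(0,0)|^2+\int_0^\infty\!\!\int_0^\infty|\partial_\xi\phi-\partial_\eta\phi|^2\,d\xi\,d\eta .
$$
Only the values of $\phi$ for $\xi,\eta\ge0$ matter, and we specify only these. We call $\phi$ \emph{admissible} if its support in this quadrant lies in one of the two sets
$$
\{\xi+\eta\le2\},\qquad \{\eta\le0.55001,\ \xi+\eta\le\nu+\tfrac12\}.
$$

\begin{lemma}\label{L1}
Let $\phi$ be admissible. Uniformly over convex sets $\cC\subset\mathbb R^{m+m'}$,
$$
\frac1T\int_T^{2T}1_\cC(\cP(t))\,dt=\gamma(\cC)+o(1),
$$
$$
\frac1T\int_T^{2T}|\cD[\phi](\tfrac12+it)|^2\,1_\cC(\cP(t))\,dt\le\cE(\phi)\gamma(\cC)+o(1).
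$$
\end{lemma}

Let $0<\eps\le10^{-6}$ be fixed. We take real smooth functions $S,Q,W$ such that
\begin{itemize}
\item $S(\xi)=0$ for $\xi\le\nu-\frac12$, and $S(\xi)+S(2\nu-\xi)=1$;
\item $Q(\eta)=0$ for $\eta\le0.35$, and $Q(\eta)=1$ for $\eta\ge0.55$;
\item $0\le W\le1$, $W(y)=1$ for $y\le\ell+\eps$, and $W(y)=0$ for $y\ge\ell+2\eps$.
\end{itemize}
The following three weights are admissible:
\begin{align*}
\phi_0&=S(\xi)(1-Q(\eta))\,W(\xi+\eta),\\
\phi_1&=S(\xi)e^{5\eta/2}\,W(\xi+\eta+0.35),\\
\phi_2&=e^{5\xi/2}Q(\eta)\,W(\xi+\eta+\nu-\tfrac12).
\end{align*}
So is $\phi_3=(\ell+3\eps-\xi-\eta)^{1/2}\phi_0$. Put $G_i=\cD[\phi_i]$ and
$$
G=G_0+G_1G_2,\qquad V(s)=\sum_n\frac{r(n)}{n^s}\Bigl(1-S\Bigl(\frac{\log n}\cL\Bigr)\Bigr),\qquad U=\bar\omega^2XV^* .
$$
The sum $V+U$ approximates $L$, and $G$ approximates $U/L$ to the right of the critical line.

\begin{lemma}\label{L2}
For $t\in[T,2T]$ outside a set of measure $o(T)$ the following hold for $j\le m$, uniformly in $|u|\le2K$.
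\begin{itemize}
\item[(a)] $|L|,|V|,|U|\le\cN e^{CR}$ and $|G_i|\le e^{CR}$ for $|v|\le20R$.
\item[(b)] $\log|L/\cN|=o(R)$ for $R/2\le v\le2R$.
\item[(c)] $(V-U)/L=1-2G+O(e^{-(\ell+\eps/2)R})$ for $v=R$.
\item[(d)] $|P(t-u/\cL)-P(t)|\le1$.
\end{itemize}
Also $|G_i(u)|\le(K+|u|)^C$ for real $|u|\le\cL^2$. The bound for $L$ in {\rm(a)}, and {\rm(d)}, hold for $j>m$ as well.
\end{lemma}

\begin{lemma}\label{L3}
One can choose $S$, $Q$ and $\eps$ so that
$$
A:=\cE(\phi_3)<0.1354,\qquad
B:=\frac{e^{10\ell}}{20}\prod_{i=1,2}\cE\bigl(e^{-10(\xi+\eta)}\phi_i\bigr)^{1/2}<0.0177 .
$$
\end{lemma}

We now derive the theorems from these lemmas. We may assume that all $c_j\ne0$.

\medskip\noindent{\it The sets of dominance.}
Let $\cC_j$ be the convex set of vectors $x$ for which $\log|c_i|+x_i\sqrt{K/2}$ is largest at $i=j$. Let $\mathcal G_j$ be the set of $t\in[T+1,2T]$ that are not exceptional in Lemma \ref{L2} and satisfy
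$$
|c_j|\cN_j\ge\exp(K^{1/3})\,|c_i|\cN_i\qquad\text{for all }i\ne j .
$$
Since $K^{1/3}=o(\sqrt K)$, Lemma \ref{L1} shows that $\mathcal G_j$ has measure $(\gamma(\cC_j)+o(1))T$. By (d),
\begin{equation}\label{stay}
\cP(t-u/\cL)\in\cC_j\qquad(t\in\mathcal G_j,\ 0\le u\le K).
\end{equation}

Fix $j\le m$ and $t\in\mathcal G_j$, and scale $F$ so that $|c_j|\cN_j=1$. Let $|u|\le2K$. By (a) we have $|F|\le e^{CR}$ for $|v|\le20R$. As $R=o(K^{1/3})$, (a) and (b) give
\begin{equation}\label{dom}
F=c_j\omega_jL_j\bigl(1+O(e^{-K^{1/3}/2})\bigr),\qquad\log|F|=o(R)\qquad(R/2\le v\le2R).
\end{equation}

\medskip\noindent{\it A rectangle.}
We use Cartan's estimate \cite[Ch.~I, Theorem 11]{Lv}: if $g$ is holomorphic and $|g|\le e^\Lambda|g(z_0)|\ne0$ for $|z-z_0|\le2e\varrho$, then $|g|\ge e^{-C\Lambda}|g(z_0)|$ for $|z-z_0|\le\varrho$, outside discs whose radii have sum at most $\varrho/10$. Take $\varrho=3R$ and $z_0=iR$ or $K+iR$. We obtain $u_1\in[0,R]$ and $u_2\in[K-R,K]$ such that $|F|\ge e^{-CR}$ on the vertical sides of
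$$
\mathcal R=\{u_1\le u\le u_2,\ |v|\le R\}.
$$

By \eqref{dom} and the gradient bound for harmonic functions, $F'/F=o(1)$ on the top side. By $F=XF^*$ and \eqref{stir}, the argument of $F$ increases by $2\nu K+o(K)$ along the bottom side. Along a vertical side it changes by $O(R)$; this is the usual application of Jensen's formula \cite[\S9.4]{Ti}, in the disc of radius $4R$ about the top corner. Hence $F$ has $\nu K/\pi+o(K)$ zeros in $\mathcal R$. They are symmetric about the real axis. Let $n_0(t)$ be the number of distinct real ones of odd order.

\medskip\noindent{\it Test functions.}
Take a smooth $\phi$ supported in $[0,\ell/2]$ and equal to $1$ on an interval of length $(\ell-\eps)/2$. Let $\mathcal A$ be spanned by the functions $\check\phi(z-x)$, where $x$ runs over the multiples of $4\pi/(\ell-\eps)$ in $[R^3,K-R^3]$. Put $\mathcal B=e^{i\ell z/2}\mathcal A$. The spaces $\mathcal A$ and $\mathcal B$ are orthogonal in $L^2(\mathbb R)$. By Parseval's identity on the interval where $\phi=1$, the coefficient vector of $g\in\mathcal A$ has norm $O(\|g\|)$. Therefore $\dim(\mathcal A\oplus\mathcal B)=(\ell-\eps)K/2\pi+o(K)$. By \eqref{gev}, every $g\in\mathcal A\oplus\mathcal B$ satisfies
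\begin{equation}\label{loc}
g(z)\ll\|g\|K\exp\bigl(\ell|v|-c\,d(u)^{2/3}\bigr),\qquad d(u)=\mathrm{dist}(u,[R^3,K-R^3]).
\end{equation}
Outside $[R,K-R]$ we have $d(u)^{2/3}\gg R^2$. In view of Lemma \ref{L2}, all integrals below over vertical segments, or over parts of the real axis outside $[R,K-R]$, are thus negligible. For $|u|>\cL^2$ the trivial bound $G_i\ll T^C$ suffices here.

Let $\mathcal W$ consist of those $g\in\mathcal A\oplus\mathcal B$ with the following property. At each zero of $F$ in $\mathcal R$, of order $\kappa$ say, $g$ vanishes to order at least $\kappa$ if $v>0$, and to order at least $\lceil\kappa/2\rceil$ if $v=0$. Counting conditions, we get
\begin{equation}\label{dim}
n:=\dim\mathcal W\ge\frac K{2\pi}(0.4-\eps)-\frac{n_0(t)}2-o(K).
\end{equation}

Put $H=c_j\omega_j(V-U)/F$. The functional equation gives $H^*=-H$. For $g\in\mathcal W$ the function $Hgg^*$ is holomorphic in $\mathcal R$, and $|H|\le e^{CR}$ on the vertical sides. So Cauchy's theorem yields
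$$
\Real\int_{u_1}^{u_2}(Hgg^*)(u+iR)\,du=o(\|g\|^2).
$$
By Plancherel's theorem $\int|gg^*|(u+iR)\,du\le e^{\ell R}\|g\|^2$. Hence (c) and \eqref{dom} allow us to replace $H$ by $1-2G$. This function is entire, and we move the path to the real axis:
$$
\|g\|^2-2\Real\int_{\mathbb R}G|g|^2\,du=o(\|g\|^2)\qquad(g\in\mathcal W).
$$

Write $g=a+b$ with $a\in\mathcal A$ and $b\in\mathcal B$. The frequencies of $G$ are at least $\nu-\frac12>\ell/2$, so $\int G|g|^2=\int Ga\bar b$. The Hermitian form on the left therefore has eigenvalues $1\pm s_i$ on $\mathcal A\oplus\mathcal B$, where the $s_i$ are the singular values of the form $\int Ga\bar b$. By the minimax principle at least $n$ of the $s_i$ exceed $1-o(1)$. Thus there are orthonormal systems $a_1,\dots,a_n\in\mathcal A$ and $b_1,\dots,b_n\in\mathcal B$ such that
\begin{equation}\label{sv}
n\le\Bigl|\int_{\mathbb R}G_0\rho\,du\Bigr|+\Bigl|\int_{\mathbb R}G_1G_2\rho\,du\Bigr|+o(K),\qquad\rho=\sum_{i\le n}a_ib_i^* .
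\end{equation}

\medskip\noindent{\it The linear part.}
With unitary Fourier transforms, the kernel $\Omega(\xi,\xi')=\sum_i\hat a_i(\xi)\overline{\hat b_i(\xi')}$ is supported in $[0,\ell/2]\times[\ell/2,\ell]$, and $\iint|\Omega|^2=n$. We have
$$
\rho(u)=\frac1{2\pi}\int_0^\ell\sigma(y)e^{-iyu}dy,\qquad\sigma(y)=\int_0^{\ell-y}\Omega(\xi,\xi+y)\,d\xi .
$$
Cauchy's inequality gives $\int_0^\ell|\sigma(y)|^2(\ell-y)^{-1}dy\le n$. Define $\rho_1$ in the same way as $\rho$, with $\sigma(y)(\ell+3\eps-y)^{-1/2}$ in place of $\sigma(y)$. Then $\|\rho_1\|^2\le n/2\pi$, and $\int G_0\rho=\int G_3\rho_1$ term by term. Moreover $\rho_1$ is the convolution of $\rho$ with a fixed kernel satisfying \eqref{gev}, so it is negligible outside $[0,K]$. Hence
\begin{equation}\label{lin}
\Bigl|\int G_0\rho\Bigr|\le\Bigl(\frac{nK}{2\pi}A(t)\Bigr)^{1/2}+o(1),\qquad A(t)=\frac1K\int_0^K|G_3(u)|^2du .
\end{equation}

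\medskip\noindent{\it The bilinear part.}
We restrict the integral to $[0,K]$ and move it to the line $v=10$. There Bessel's inequality gives
$$
\sum_i|a_i|^2\le\frac1{2\pi}\int_0^\infty e^{-20\xi}d\xi,\qquad
\sum_i|b_i^*|^2\le\frac1{2\pi}\int_{-\infty}^\ell e^{20\xi}d\xi .
$$
So $|\rho|\le e^{10\ell}/40\pi$ on this line, and
\begin{equation}\label{bil}
\Bigl|\int G_1G_2\rho\Bigr|\le\frac K{2\pi}B(t)+o(1),\qquad B(t)=\frac{e^{10\ell}}{20K}\int_0^K|G_1G_2|(u+10i)\,du .
\end{equation}

\medskip\noindent{\it Completion of the proof.}
Insert \eqref{lin} and \eqref{bil} in \eqref{sv} and use $\sqrt{xy}\le\frac9{20}x+\frac59y$. This gives
$$
n\le\frac K{2\pi}\Bigl(\frac{100}{99}A(t)+\frac{20}{11}B(t)\Bigr)+o(K).
$$
Comparing with \eqref{dim}, we find that, uniformly for $t\in\mathcal G_j$,
$$
n_0(t)\ge\frac K\pi\Bigl(0.4-\eps-\frac{100}{99}A(t)-\frac{20}{11}B(t)\Bigr)-o(K).
$$
The value $G_i(u+10i)$ is that of $\cD[e^{-10(\xi+\eta)}\phi_i]$ at $\frac12+i(t-u/\cL)$. By \eqref{stay}, Lemma \ref{L1} and Cauchy's inequality,
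$$
\int_{\mathcal G_j}A(t)\,dt\le(A\gamma(\cC_j)+o(1))T,\qquad\int_{\mathcal G_j}B(t)\,dt\le(B\gamma(\cC_j)+o(1))T .
$$
By Lemma \ref{L3}, $\frac{100}{99}A+\frac{20}{11}B<0.16895$, and $(0.4-\eps-0.16895)/\nu>0.10501$. The sets $\mathcal G_j$ are disjoint, and each zero is counted by $n_0(t)$ for a set of $t$ of measure at most $K/\cL$. Therefore
\begin{equation}\label{final}
N_0(T)\ge\Bigl(0.10501\sum_{j\le m}\gamma(\cC_j)-o(1)\Bigr)\frac T\pi\log T .
\end{equation}
If $m'=0$ the sum equals $1$, and Theorem 1 follows.

The Epstein zeta-function is a constant multiple of $\sum_\psi\bar\psi(\mathfrak c)L_\psi$ for some ideal class $\mathfrak c$. Here $L_\psi=L_{\psi'}$ exactly when $\psi'\in\{\psi,\bar\psi\}$. The values $\psi(\mathfrak c)$ are equidistributed in a group of roots of unity, so $\Real\psi(\mathfrak c)=0$ for at most half of the characters. Genus theory gives $m'\le\tau(D)=D^{o(1)}$. Siegel's bound for the class number then gives $m\ge D^{1/3}$ for large $D$.

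As $T\to\infty$, the sum in \eqref{final} tends to the $\gamma$-probability that $\max_{j\le m}x_j>\max_{j>m}x_j$. As $D\to\infty$, the first maximum is asymptotic to $\sqrt{2\log m}$ in probability, while the second is $o(\sqrt{\log D})$. So this probability tends to $1$, and Theorem 2 follows.

\section{Estimation of the non-diagonal terms}

Let $\mathbf x(p)$ be independent random variables, uniform on the unit circle, and extend $\mathbf x$ completely multiplicatively. To a Dirichlet polynomial $E(s)=\sum e_nn^{-s}$ we attach the random variable $\mathbf E=\sum e_n\mathbf x(n)n^{-1/2}$, written in bold type; $\mathbb E$ denotes expectation. For a smooth compactly supported $\phi$ of one variable put $L[\phi](s)=\sum r(n)\phi(\log n/\cL)n^{-s}$. Let $w(x)$ be a fixed finite positive combination of functions $\exp(-\lambda\log^2(x/x_0))$ with $\lambda,x_0>0$.

\begin{lemma}\label{L4}
Let $\cD$ be a Dirichlet polynomial of one of three kinds: one with frequencies at most $2$ and coefficients at most $T^{o(1)}$; or $\cD[\phi]$ with $\phi$ admissible; or $L[\phi]$ with $\phi$ supported in $\xi\le\nu+\frac12$. In the last two cases $L$ is cuspidal. Let $E_1,E_2$ have length and coefficients at most $T^{o(1)}$. Then
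$$
\frac1T\int_0^\infty(|\cD|^2E_1\bar E_2)(\tfrac12+it)\,w(t/T)\,dt=\mathbb E\bigl(|\mathbf D|^2\mathbf E_1\bar{\mathbf E}_2\bigr)\int_0^\infty w+O(T^{-c}).
$$
\end{lemma}

We first fix notation. In this section $\delta>0$ is arbitrarily small, and
$$
M=e^{0.55002\cL},\qquad\text{so that}\quad M^4\le T^{1-c}.
$$
For $a,b\le M$ the function
$$
\Phi(z)=\Phi_{a,b}(z)=(ab)^{k/2}y^kf(az)\overline{f(bz)},\qquad z=x+iy,
$$
is invariant under $\Gamma_0(qab)$. Let $\varphi$ be the lift of $f$ to $\mathrm{SL}_2(\mathbb R)$ and $d_a=\mathrm{diag}(a^{1/2},a^{-1/2})$. Then $\Phi$ lifts to $\varphi(d_ag)\overline{\varphi(d_bg)}$. Each Lie derivative of $\varphi$ is bounded, so $\|\Delta^i\Phi\|^2\ll_i(ab)^{1+\delta}$ for $i\ge0$, with respect to $dx\,dy/y^2$.

Let $u_j=\sqrt y\sum_{h\neq0}\rho_j(h)K_{it_j}(2\pi|h|y)e^{2\pi ihx}$ run over an orthonormal basis of Maass cusp forms for $\Gamma_0(qab)$. Sums over $j$ are understood to include the corresponding integrals of Eisenstein series. Put $\theta_j=|\Image t_j|$, so that $\theta_j\le1/4$ by Selberg's bound, and $\Sigma_j(x)=\sum_{1\le h\le x}\rho_j(h)$. Theorems 2 and 7 of Deshouillers and Iwaniec \cite{DI} give, for $x,Z,Q_1\ge1$,
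\begin{align}
\sum_{|t_j|\le Z}e^{-\pi|t_j|}|\Sigma_j(x)|^2&\ll\Bigl(Z^2+\frac{x^{1+\delta}}{qab}\Bigr)x,\label{DI2}\\
\sum_{\text{levels}\,\le Q_1}\ \sum_{\theta_j>0}Z^{4\theta_j}|\Sigma_j(x)|^2&\ll(Q_1x)^\delta(Q_1+x+Z\sqrt x)\,x.\label{DI7}
\end{align}
We need a companion to \eqref{DI7} for the spectral coefficients of $\Phi$.

\begin{lemma}\label{L5}
$\displaystyle\sum_{a,b\le M}\frac1{ab}\sum_{\theta_j>0}M^{2\theta_j}|\langle\Phi_{a,b},u_j\rangle|^2\ll M^{2+\delta}.$
\end{lemma}

\begin{proof}
Let $g_0=\mathrm{diag}(M,M^{-1})$ act by right translation, and put $e^\varrho=M^2$. In the spectral expansion of $\langle g_0\Phi,\Phi\rangle$, the number $|\langle\Phi,u_j\rangle|^2$ is multiplied by the spherical function
$$
\frac1{2\pi}\int_0^{2\pi}(\cosh\varrho+\sinh\varrho\cos\alpha)^{-1/2\pm it_j}d\alpha .
$$
This is at least $M^{2\theta_j-1}$ if $\theta_j>0$, and is $O(M^{-1}\log M)$ otherwise. The constant function contributes a non-negative amount. Hence
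$$
\sum_{\theta_j>0}M^{2\theta_j}|\langle\Phi,u_j\rangle|^2\le M\langle g_0\Phi,\Phi\rangle+O(\|\Phi\|^2\log M).
$$

Put $\Psi(g)=\varphi(gg_0)\overline{\varphi(g)}$. This function is bounded and left $\Gamma_0(q)$-invariant. Let $\mathrm{Av}$ denote the mean value over a sufficiently deep congruence quotient; it is invariant under left translation by each $d_a$. The ratio of $\langle g_0\Phi,\Phi\rangle$ to the covolume of $\Gamma_0(qab)$ is $\mathrm{Av}\,\Psi(d_ag)\overline{\Psi(d_bg)}$. So it suffices to prove
\begin{equation}\label{hecke}
\mathrm{Av}\Bigl|\sum_{a\le M}\Psi(d_ag)\Bigr|^2\ll M^{1+\delta}.
\end{equation}
There are $O(M^\delta)$ choices for the part of $a$ composed of primes dividing $q$. By the triangle inequality and invariance, we may sum only over $a\le M'$ with $(a,q)=1$, where $M'\le M$.

For such $a,b$ we have $\mathrm{Av}\,\Psi(d_ag)\overline{\Psi(d_bg)}=\mathrm{Av}\,(\mathcal T_n\Psi)\bar\Psi$. Here $n=ab/(a,b)^2$, and $\mathcal T_n$ is the average over the double coset of $\mathrm{diag}(n,1)$. On a spectral component with normalized Hecke eigenvalues $\lambda(n)$, this operator acts by the multiplicative function
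$$
\lambda^\circ(n)=n^{-1/2}\prod_{p\mid n}(1+p^{-1})^{-1}\sum_{d^2\mid n}\frac{\mu_0(d)}d\lambda(n/d^2),\qquad|\lambda^\circ(n)|\le1,
$$
where $\mu_0$ is the M\"obius function. The left side of \eqref{hecke} is thus at most the integral of
\begin{equation}\label{mult}
\sum_{d\le M}\Bigl(\sum_{n\le M/d,\ (n,q)=1}|\lambda^\circ(n)|\Bigr)^2
\end{equation}
against the spectral measure of $\Psi$, which has total mass $O(1)$.

The quantity \eqref{mult} is always $O(M^2)$. The mean of $\Psi$ is the matrix coefficient of a lowest weight vector, a constant multiple of $(M+M^{-1})^{-k}$. So the constants carry mass $O(M^{-2})$. The Casimir operator applied to $\Psi$ is $O(M^4)$, so the components with eigenvalue exceeding $M^5$ in modulus also carry mass $O(M^{-2})$. On all other components $\sum_{n\le x,\,(n,q)=1}|\lambda(n)|^2\ll x(xM)^\delta$. For Maass forms this is Iwaniec's bound \cite[Proposition 19.6]{DFI}, and for holomorphic forms and Eisenstein series $|\lambda(n)|\le\tau(n)$. On these components \eqref{mult} is $O(M^{1+3\delta})$. This proves \eqref{hecke}.
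\end{proof}

\begin{proof}[Proof of Lemma \ref{L4}]
The diagonal gives the main term. The function $\hat w(y)=\int_0^\infty w(x)e^{-ixy}dx$ decays rapidly, which settles the first case. In the other cases $\cD E_i$ is a sum of $T^{o(1)}$ expressions
$$
\sum_{a\le M}\alpha_a\sum_nr(n)\,\phi_a\Bigl(\frac{\log an}\cL\Bigr)(an)^{-s},\qquad|\alpha_a|\le T^{o(1)},
$$
where the $\phi_a$ are uniformly smooth and supported in $[-C,\nu+0.51]$. By symmetry it is enough to treat positive shifts. We must show that $\sum_{a,b\le M}|\mathcal O(a,b)|\ll T^{-c}$, where
$$
\mathcal O(a,b)=\sum_{h\ge1}\ \sum_{an_1-bn_2=h}\frac{r(n_1)\overline{r(n_2)}}{\sqrt{an_1bn_2}}\,
\phi_a\Bigl(\frac{\log an_1}\cL\Bigr)\tilde\phi_b\Bigl(\frac{\log bn_2}\cL\Bigr)\hat w\Bigl(T\log\frac{an_1}{bn_2}\Bigr)
$$
and $\tilde\phi_b$ is a second family of such weights.

Put $N=(an_1+bn_2)/2$. Only $h\le NT^{\delta-1}$ matters, and then $h\le M$. We replace the product of the last three factors by
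$$
\Bigl(\frac{\sqrt{an_1bn_2}}N\Bigr)^k\Xi_h(N),\qquad\Xi_h(N)=(\phi_a\tilde\phi_b)\Bigl(\frac{\log N}\cL\Bigr)\hat w\Bigl(\frac{Th}N\Bigr).
$$
This changes the product by $O(T^{3\delta-1})$, so the total error is $O(M^3T^{4\delta-1})$. Up to this error, Mellin inversion gives
\begin{equation}\label{mel}
\mathcal O(a,b)=\frac1{\sqrt{ab}}\sum_{h\le M}\frac1{2\pi i}\int_{(1/2)}\tilde\Xi_h(s)Z_h(s)\,ds,
\end{equation}
where $\tilde\Xi_h(s)=\int_0^\infty\Xi_h(N)N^{s-1}dN$ and
$$
Z_h(s)=\sum_{an_1-bn_2=h}\frac{r(n_1)\overline{r(n_2)}}{\sqrt{n_1n_2}}\Bigl(\frac{\sqrt{an_1bn_2}}N\Bigr)^kN^{-s}.
$$

We continue $Z_h$ by Selberg's method (see \cite{Sa}). The Mellin transform in $y$ of the $h$-th Fourier coefficient of $\Phi$ is $(4\pi)^{-s-k}\Gamma(s+k)Z_h(s)$. The spectral expansion of $\Phi$ therefore gives, for $\Real s>0$,
$$
Z_h(s)=\sum_j\langle\Phi,u_j\rangle\frac{\rho_j(h)}{h^{s+1/2}}\Gamma_j(s),\qquad
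\Gamma_j(s)=\frac{(4\pi)^{s+k}\prod_\pm\Gamma\bigl(\frac{s+1/2\pm it_j}2\bigr)}{4\pi^{s+1/2}\Gamma(s+k)} .
$$
Put $\sigma_j=-\frac12+\theta_j+\delta<0$. For $\sigma_j\le\Real s\le\frac12$ and $|\Image s|\le\cL^{3/4}$, Stirling's formula gives $\Gamma_j(s)\ll T^\delta e^{-\pi|t_j|/2}$.

Larger $|\Image s|$ can be discarded. Indeed, the Mellin transform of $\hat w$ is $\Gamma(s)e^{-i\pi s/2}\int w(x)x^{-s}dx$, which has Gaussian decay on $\Real s=1$. By the convolution theorem and \eqref{gev},
$$
\tilde\Xi_h(\sigma+i\tau)\ll T^C\bigl(e^{-c\tau^2}+e^{-c(\cL|\tau|)^{2/3}}\bigr)\qquad(|\sigma|\le\tfrac12).
$$
For $|\tau|\ge\cL^{3/4}$ this is smaller than any power of $(T|\tau|)^{-1}$. So we truncate \eqref{mel} at height $\cL^{3/4}$ and move the $j$-th term to $\Real s=\sigma_j$, with negligible error. On that line
$$
h^{-s}\tilde\Xi_h(s)=T^s\int_0^\infty(\phi_a\tilde\phi_b)\Bigl(\frac{\log(Th/y)}\cL\Bigr)\hat w(y)y^{-s-1}dy\ll T^{\sigma_j},
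$$
and the same bound holds after applying $h\,\partial/\partial h$. Partial summation in $h$ now bounds $\sum|\mathcal O(a,b)|$, apart from the errors already estimated, by
\begin{equation}\label{spec}
T^{-1/2+3\delta}\max_{1\le x\le M}\ \sum_{a,b\le M}\sum_jT^{\theta_j}\frac{|\langle\Phi,u_j\rangle|}{\sqrt{ab}}\,e^{-\pi|t_j|/2}\frac{|\Sigma_j(x)|}{\sqrt x}.
\end{equation}

For the terms with $\theta_j=0$ we use Cauchy's inequality in dyadic ranges of $t_j$, the bounds for $\|\Delta^i\Phi\|$, and \eqref{DI2}. Their sum is
$$
\ll T^\delta\sum_{a,b\le M}(1+M/ab)^{1/2}\ll T^\delta M^2 .
$$
For $\theta_j>0$ we have $T^{\theta_j}\le(T/M^4)^{1/4}M^{\theta_j}M^{3\theta_j}$. Apply Cauchy's inequality in $a,b,j$, then Lemma \ref{L5}, and \eqref{DI7} with $Q_1=qM^2$ and $Z=M^{3/2}$. Each level occurs $O(M^\delta)$ times, so the sum of these terms is $\ll T^\delta(T/M^4)^{1/4}M^2$. Thus \eqref{spec} is
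$$
\ll T^{4\delta}(M^2T^{-1/2}+MT^{-1/4})\ll T^{-c}.\qedhere
$$
\end{proof}

\section{The distribution of the values on the critical line}

In this section we prove Lemma \ref{L1}. For $\Real\alpha=1$ put $\mathbf L(\alpha)=\sum r(n)\mathbf x(n)n^{-1/2-\alpha/\cL}$. The random Euler products below have independent factors of the form
$$
\mathbf Z_p=\exp\Bigl(b_p\frac{\mathbf x(p)}{\sqrt p}+\sum_{i\ge2}b_{p,i}\frac{\mathbf x(p)^i}{p^{i/2}}\Bigr)
$$
with bounded coefficients. For such factors and a fixed integer $n\ge1$,
\begin{equation}\label{local}
\mathbb E\mathbf Z_p=1,\qquad\mathbb E|\mathbf Z_p|^{2n}=1+n^2|b_p|^2/p+O(p^{-3/2}).
\end{equation}

Let $\mathbf R=\mathbf L(\alpha)/\mathbf L(\beta)$, where $\Real\alpha=\Real\beta=1$. Here $b_p=r(p)(p^{-\alpha/\cL}-p^{-\beta/\cL})$, and $\sum|b_p|^2/p\ll\log(|\alpha|+|\beta|)$. So each fixed moment of $\mathbf R$, or of any subproduct, is $O((|\alpha|+|\beta|)^C)$. For fixed $p,\alpha,\beta$ the factor $\mathbf Z_p$ tends to $1$ as $T\to\infty$. Let $\mathbf R'$ correspond to $\alpha',\beta'$. By \eqref{RS} and Frullani's integral,
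\begin{align}
\mathbb E\,\mathbf R\overline{\mathbf R'}&\to\exp\int_0^\infty(e^{-\alpha y}-e^{-\beta y})\overline{(e^{-\alpha'y}-e^{-\beta'y})}\,\frac{dy}y\notag\\
&=\frac{(\alpha+\bar\beta')(\beta+\bar\alpha')}{(\alpha+\bar\alpha')(\beta+\bar\beta')}
=1+\frac{(\alpha-\beta)(\bar\alpha'-\bar\beta')}{(\alpha+\bar\alpha')(\beta+\bar\beta')}.\label{cov}
\end{align}
This is the value of the sesquilinear form of $\cE$ at the pair $e^{-\alpha\xi-\beta\eta}$, $e^{-\alpha'\xi-\beta'\eta}$.

By Fourier inversion, $\phi$ is an integral of the functions $e^{-\alpha\xi-\beta\eta}$ against a rapidly decreasing weight on $\Real\alpha=\Real\beta=1$. The variable $\mathbf D$ attached to $\cD[\phi]$ is the same integral of $\mathbf R$. By Minkowski's inequality and dominated convergence,
$$
\mathbb E|\mathbf D|^4\ll1,\qquad\mathbb E|\mathbf D|^2\to\cE(\phi).
$$

Define $\mathbf D^\sharp$ by the same integral, keeping only the factors of $\mathbf R$ with $p>Y$. As $\log Y=o(\cL)$, we have $\sum_{p\le Y}|b_p|^2/p\to0$ for fixed $\alpha,\beta$. So the product over $p\le Y$ tends to $1$ in $L^2$. Its higher moments are bounded, so it also tends to $1$ in $L^4$. Hence $\mathbb E|\mathbf D-\mathbf D^\sharp|^4\to0$.

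The variable $\mathbf D^\sharp$ is independent of the random vector $\boldsymbol{\cP}$ attached to $\cP$. This vector is a sum of independent centred terms of size $O(K^{-1/2})$. By \eqref{RS} and $\log\log Y\sim K$, its moments tend to those of $\gamma$. For every polynomial $\Pi$ we conclude that
$$
\mathbb E\,|\mathbf D|^2\Pi(\boldsymbol{\cP})\to\cE(\phi)\int\Pi\,d\gamma .
$$

Consider the image of the measure $T^{-1}|\cD[\phi](\frac12+it)|^2w(t/T)\,dt$ under $\cP$. By Lemma \ref{L4} its moments tend to those of $\cE(\phi)(\int w)\gamma$, so it converges weakly to this measure. Weak convergence to an absolutely continuous finite measure is uniform over convex sets \cite{Ra}, and hence over their complements. We can choose $w\ge1_{[1,2]}$ with $\int w$ arbitrarily close to $1$. This gives the second assertion of Lemma \ref{L1}. The same argument with $\cD=1$, applied to $\cC$ and to its complement, gives the first.\hfill$\square$

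\section{The proof of the pointwise estimates}

Here we prove Lemma \ref{L2}. ``Almost all $t$'' means all $t\in[T,2T]$ outside a set of measure $o(T)$. The mean squares of $P$ and $P'$ are $O(K)$ and $O(\log^2Y)$. So $|P(t)|\le K^{2/3}$ for almost all $t$. Also $\cL^{-1}\int_{-2K}^{2K}|P'(t-u/\cL)|\,du$ has mean $O(K^{-2})$, which proves (d).

\medskip\noindent{\it Bounds on the real axis.}
Put $\mathcal M(s)=\sum\mu(a)(1-Q(\log a/\cL))a^{-s}$. As in \cite{RS}, we replace $e^{\pm P}$ by short Dirichlet polynomials:
$$
E^\pm=\sum_{i\le K^2}\frac{(\pm P(t))^i}{i!},\qquad|e^{\mp P}E^\pm-1|\le2^{-K^2}e^{3|P|}.
$$
Their length is at most $T^{1/K}$. Since $\mathbb Ee^{12|\mathbf P|}\le e^{CK}$, the variables $e^{\mp\mathbf P}\mathbf E^\pm$ are bounded in $L^4$. For $\Real\alpha=1$ we have
$$
\sum_{p\le Y}\frac{|p^{-\alpha/\cL}-1|^2}p+\sum_{p>Y}p^{-1-2/\cL}\ll\log(K+|\alpha|).
$$
So by \eqref{local} the variables $(\mathbf L(\alpha)e^{-\mathbf P})^{\pm1}$ have $L^4$-norm $O((K+|\alpha|)^C)$. Fourier inversion as in \S5, Cauchy's inequality and Lemma \ref{L4} give
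$$
\frac1T\int_T^{2T}\bigl(|V(u)E^-|^2+|\mathcal M(u)E^+|^2+|G_i(u)|^2\bigr)dt\ll(K+|u|)^C\qquad(|u|\le\cL^2).
$$
To apply Lemma \ref{L4} here, translate $t$ by $u/\cL$; this only rotates the coefficients of $E^\pm$. The derivatives in $u$ are polynomials of the same types and satisfy the same bound.

Now integrate against $(K+|u|)^{-C-2}du$ and apply Chebyshev's inequality. On a unit interval we have $\sup|g|^2\ll\int(|g|^2+|g'|^2)$. For almost all $t$ and all $|u|\le\cL^2$ we obtain
\begin{equation}\label{line}
|V(u)|/\cN,\quad|\mathcal M(u)|\,\cN,\quad|G_i(u)|\ \le(K+|u|)^C .
\end{equation}

\medskip\noindent{\it The approximate functional equation.}
Let $\phi^\flat$ be real, smooth, compactly supported and equal to $1$ on $[0,5]$. Put $L^\flat=L[\phi^\flat]$ and $U^\flat=L^\flat-V=L[\phi]$, where $\phi=S\phi^\flat$. Since $5>2\nu$, the usual shift of a Mellin integral far to the left gives $L=L^\flat+O(T^{-1})$ in our range. Next,
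$$
U^\flat(z)=\int_{\mathbb R}L(z-x)\check\phi(x)\,dx .
$$
This holds termwise where the Dirichlet series converges absolutely, and everywhere by continuation. In this integral use $L=\bar\omega^2XL^*$ and, for $|x|\le\cL^2$, the consequence $X(z-x)=X(z)e^{-2i\nu x}(1+O(|x|/\cL))$ of \eqref{stir}. Since $\phi(2\nu-\xi)=1-S(\xi)$ for $\xi\ge0$, the main term is exactly $U(z)$. Thus
$$
U^\flat(z)-U(z)\ll\frac1\cL\int_{|x|\le\cL^2}|L(z-x)|\,|x\check\phi(x)|\,dx+T^{-1}.
$$
For $|v|\le21R$ the mean square of $L$ over $t$ is $O(e^{CR}\log T)$. This follows from the classical approximate functional equation, the mean value theorem for Dirichlet polynomials and the Rankin--Selberg bound. Hence $U^\flat-U$ has mean square $O(e^{CR-K})$. Integrate against $(1+|u|)^{-2}du\,dv$ and use the subharmonicity of $|U^\flat-U|^2$. For almost all $t$ we get
\begin{equation}\label{afe}
|U^\flat-U|\le e^{-K/3}(1+|u|)\qquad(|u|\le\cL^2,\ |v|\le20R).
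\end{equation}
On the real axis $|U|=|V|$, and $\cN\ge\exp(-K^{2/3})$. So the bound \eqref{line} for $V$ also holds for $U^\flat$ and $L^\flat$.

\medskip\noindent{\it Leaving the real axis.}
Let $E$ be a Dirichlet polynomial with frequencies in $[\beta,C]$ and coefficients $O(T^C)$. Suppose that $|E(u)|\le\Lambda(K+|u|)^C$ for $|u|\le\cL^2$, where $\Lambda\ge e^{-K}$. For fixed $\delta>0$ take a smooth $\phi$ that equals $1$ on $[\beta,C]$ and is supported in $[\beta-\delta,C+1]$. Then $E(z)=\int E(x)\check\phi(z-x)\,dx$. We have $\log K=o(R)$, and $\delta$ is arbitrary. So \eqref{gev} gives, for $|u|\le2K$ and $|v|\le20R$,
\begin{equation}\label{off}
|E(z)|\le\Lambda e^{CR},\qquad\text{and}\qquad|E(z)|\le\Lambda e^{-\beta v+o(R)}\quad\text{if }v\ge0 .
\end{equation}
Together with \eqref{line} and \eqref{afe}, this proves (a).

The frequencies of $L^\flat\mathcal M-1$ are at least $0.35$. For $R/2\le v\le2R$, the estimate \eqref{off} therefore gives $L^\flat\mathcal M=1+o(1)$. It also gives $|L^\flat|\le\cN e^{o(R)}$ and $|\mathcal M|\le\cN^{-1}e^{o(R)}$. This proves (b).

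For (c) we compute with formal Dirichlet series. Put $\tilde L(s)=L(s-5/(2\cL))$. Then
\begin{itemize}
\item $G_0$ agrees with $U^\flat\mathcal M$ up to frequency $\ell+\eps$;
\item $G_1$ agrees with $U^\flat/\tilde L$ up to frequency $\ell+\eps-0.35$, and neither has a frequency below $\nu-\frac12$;
\item $G_2$ agrees with $\tilde L\cdot(L^{-1}-\mathcal M)$ up to frequency $\ell+\eps-\nu+\frac12$, and neither has a frequency below $0.35$.
\end{itemize}
Consequently $G=G_0+G_1G_2$ agrees with $U^\flat/L$ up to frequency $\ell+\eps$. So all frequencies of $GL^\flat-U^\flat$ exceed $\ell+\eps$. By \eqref{off} and (b),
$$
|G-U^\flat/L^\flat|\le e^{-(\ell+\eps)R+o(R)}\qquad(v=R).
$$
Since $V=L^\flat-U^\flat$, assertion (c) now follows from \eqref{afe}.

Finally let $j>m$. Then $L_j$ is a product of two Dirichlet L-functions, and $P_j$ is the sum of their prime sums. We apply the proof of (a) to each factor, with $i\nu$ in place of $2i\nu$ in \eqref{stir} and $S(\xi+\nu/2)$ in place of $S(\xi)$. The frequencies of $V$ are now at most $(\nu+1)/2<2$, so only the first case of Lemma \ref{L4} is needed. If the factor is $\zeta(s)$, its pole changes the two integral representations by $O(T^{-1})$. Multiplying the two bounds gives $|L_j|\le\cN_je^{CR}$.\hfill$\square$

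\section{The choice of the weights}

It remains to prove Lemma \ref{L3}. For $0\le x\le1$ put
$$
S_0(x)=10x^3-15x^4+6x^5,\qquad Q_0(x)=\frac{x+6x^4}7 .
$$
On the intervals where $S$ and $Q$ are not prescribed, take
$$
S(\xi)=S_0(\xi-\nu+\tfrac12),\qquad Q(\eta)=Q_0(5\eta-\tfrac74).
$$
The derivatives $S',Q'$ can be approximated in $L^2$ by smooth functions with the same supports and integrals, preserving the symmetry of $S'$. The operator $\partial_\xi-\partial_\eta$ annihilates functions of $\xi+\eta$, so $W$ is never differentiated. It is therefore enough to prove strict inequalities for these $S,Q$ in the limit $\eps\to0$.

\medskip\noindent{\it The constant $A$.}
In this limit
$$
A=\iint_{x,\eta\ge0,\ x+\eta\le0.9}(0.9-x-\eta)\bigl(S_0'(x)(1-Q(\eta))+S_0(x)Q'(\eta)\bigr)^2dx\,d\eta .
$$
We expand the square and integrate the cross term by parts in both variables. This gives
\begin{align*}
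A={}&\frac12\int_0^{0.9}(0.9-x)^2S_0'(x)^2dx+\int_0^{0.9}(2Q-Q^2)(\eta)\,J_1(0.9-\eta)\,d\eta\\
&+\int_0^{0.9}Q'(\eta)^2J_2(0.9-\eta)\,d\eta,
\end{align*}
where
\begin{align*}
J_1(y)&=\int_0^y(y-x)S_0S_0''\,dx=20y^6-\tfrac{450}7y^7+\tfrac{1065}{14}y^8-40y^9+8y^{10},\\
J_2(y)&=\int_0^y(y-x)S_0^2\,dx=\tfrac{25}{14}y^8-\tfrac{25}6y^9+\tfrac{23}6y^{10}-\tfrac{18}{11}y^{11}+\tfrac3{11}y^{12}.
\end{align*}
Extending the first integral to $[0,1]$ bounds the first term by $\frac57(\frac4{25}+\frac1{44})<0.130520$. The other two terms are integrals of piecewise polynomials, with values $0.001835\ldots$ and $0.003032\ldots$ respectively. Hence $A<0.13539$.

\medskip\noindent{\it The constant $B$.}
We extend the ranges of integration, using the polynomial $S_0$ on all of $[0,\infty)$. This only increases the integrals. We obtain $B^2\le e^7B_1B_2/400$, where
\begin{align*}
B_1&=\frac1{15}\int_0^\infty(S_0'-\tfrac52S_0)^2e^{-20x}dx=\frac1{15}\int_0^\infty(S_0'^2-\tfrac{175}4S_0^2)e^{-20x}dx,\\
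B_2&=\frac1{15}\int_0^\infty(Q'-\tfrac52Q)^2e^{11-20\eta}d\eta=\frac1{15}\int_0^\infty(Q'^2-\tfrac{175}4Q^2)e^{11-20\eta}d\eta .
\end{align*}
We have exactly
$$
\int_0^\infty S_0'^2e^{-20x}dx=0.002399625,\qquad\int_0^\infty S_0^2e^{-20x}dx=0.000018615375,
$$
so $B_1<1.05681\cdot10^{-4}$. Let $I_n=\int_0^1x^ne^{4(1-x)}dx$. Then $I_0=(e^4-1)/4$ and $I_n=(nI_{n-1}-1)/4$, and
$$
15B_2=\frac5{49}(I_0+48I_3+576I_6)-\frac{175}4\Bigl(\frac{I_2+12I_5+36I_8}{245}+\frac1{20}\Bigr)=16.21614\ldots
$$
Thus $B_2<1.08108$, and $B^2<3.1323\cdot10^{-4}<0.0177^2$. This proves Lemma \ref{L3} and completes the proof of both theorems.\hfill$\square$

\end{document}
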